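\documentclass[a4paper,twoside,notitlepage,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\title[Resolving symmetric products]{Resolving the symmetric products of a smooth variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Sgot}{\mathfrak{S}}
\newcommand{\st}{\mathrm{st}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
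\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
We prove that every symmetric product of a smooth quasi-projective variety
over an infinite field has a resolution of singularities by an algebraic
space, provided that the characteristic is not $2$ or that the dimension is
even. No condition relates the characteristic to the number of points. With
the same proviso, the symmetric products of a smooth projective family over a
Noetherian local ring with infinite residue field have a simultaneous
resolution. Those of projective space have a resolution that is smooth over
the integers.

The place of the Hilbert scheme is taken by a smooth moduli stack of divisors
on iterated dilatations of a curve. Its stability condition comes from
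L\"uroth's theorem.
\end{abstract}

\maketitle

The symmetric product $\Sym^n(X/S)$ of a smooth family $X\to S$ is singular as
soon as $n\geq 2$ and the fibres have dimension at least two. For surfaces the
Hilbert scheme repairs this. It is smooth by a theorem of Fogarty (\cite{Fo}),
and Haiman (\cite{Ha}) identified it, for the complex plane, with an explicit
blow-up of the symmetric product. Ekedahl and Skjelnes (\cite{ES}) proved both
statements over an arbitrary base. They also defined the blow-up in all
dimensions and showed that it is the good component of the Hilbert scheme. From
dimension three on this is no longer a resolution. The good component is
singular already for four points, and in higher dimensions it need not be
Gorenstein (\cite{GM}). The question remains whether anything smooth can play
the part that the Hilbert scheme plays for surfaces.

In characteristic zero a resolution exists by Hironaka's theorem (\cite{Hi}).
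In the tame case one can also blow up $X^n$ until the stabilisers are abelian,
following Ulyanov (\cite{Ul}), and then apply a theorem of Bergh (\cite{Be}).
The difficulty lies in characteristic $p\leq n$, where the quotient is wild and
the Sylow subgroups of $\Sgot_n$ are products of iterated wreath products.
Yasuda (\cite{Ya}) has shown that quotients by permutation actions are
canonical, and weighted blow-ups have been used to study linear quotients by
groups of order $p$ (\cite{FL}, \cite{PRY}). The general resolution theorems for
threefolds (\cite{CP}) and in large characteristic (see \cite{PS}) do not reach
this case. Proofs of resolution in full generality have been announced
(\cite{Hu}, \cite{Ti}), and we make no use of them.

Our main result, Theorem (\ref{main}), is the following. \emph{Let $X$ be a
smooth quasi-projective variety over an infinite field, and assume that the
characteristic is not $2$ or that $\dim X$ is even. Then for every $n$ there is
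a smooth algebraic space that is proper and birational over $\Sym^nX$.} For
projective $X$ the function field of $\Sym^nX$, which is also that of the good
component, therefore has a smooth proper model. The construction works in
families. It shows that good reduction is inherited by symmetric products
(Theorem (\ref{goodred})), and that $\Sym^n(\bP^d_{\bZ})$ has a resolution that
is smooth over $\bZ$, the prime $2$ included (Corollary (\ref{examples})).

In three respects this is less than Fogarty's theorem gives for surfaces. Our
resolutions are algebraic spaces, and we do not show that they are projective.
They depend on the choice of a pencil on $X$, and they also modify a part of
the smooth locus. Finally, for a general variety of odd dimension in
characteristic $2$ we resolve only $\Sym^n(X\times\bP^1)$, which is birational
to $\Sym^nX\times\bP^n$.

The idea is as follows. In the compactification of Fulton and MacPherson
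(\cite{FM}) a cluster of points is magnified until it falls apart. The magnified
picture is defined up to translation and scaling. In characteristic $p$ it may be
invariant under a finite group of translations, and this is where the wild
stabilisers come from. We magnify only the values of one function, so that the
pictures live on lines. A picture with a translation symmetry is then pulled
back from another line by an additive polynomial. We forbid \emph{all} pictures
that are pulled back by a polynomial $P$ of degree greater than one, a condition
that makes sense over $\bZ$. When such a picture threatens to appear we magnify
the function $P$ instead of the coordinate. This produces curves
$P(u)=\tau\varphi$ with non-reduced special fibre. L\"uroth's theorem singles
out $P$ and makes the replacement unique.

Several ingredients are borrowed. Magnifying in levels is Ulyanov's device, and
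the equations of our curves are key polynomials in the sense of MacLane
(\cite{Ma}). Exchanging multiple covers for non-reduced curves is familiar from
the birational geometry of stable maps of low degree (\cite{CCC}). A function on
$X$ will in general have critical points, and to deal with them we use
expansions in the manner of Li (\cite{Li}).

The paper is organised as follows. In Section 1 we construct a smooth stack of
towers of dilatations, and in Section 2 we define stability. The technical core
consists of Sections 3 and 4, where a change of scale in an explicit chart is
used to prove that the stable towers form a proper stack. Section 5 deduces a
resolution when $X$ is smooth over a curve. In Section 6 we allow critical
points, and the main theorems are proved in Section 7.

\section{Towers of dilatations}

In this section we construct a smooth stack over the symmetric product. It is
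far from separated, and the next three sections select a proper open part of it.

\subsection{Conventions}
The base $S$ is a Noetherian scheme. Until Section 6 we fix smooth separated
morphisms of finite type
$$X\xrightarrow{\ x\ }C\longrightarrow S$$
between schemes, of relative dimensions $e\geq1$ and $1$. As $X$ is flat over
$S$, the algebraic space $\Sym^n(X/S)$ is the $n$'th divided power of $X$. Hence a
finite flat $B$-scheme of degree $n$ with an $S$-morphism to $X$ defines a
$B$-point of $\Sym^n(X/S)$, by the norm map (\cite{ES}, \cite{Ry}).

A \emph{resolution} of $\Sym^n(X/S)$ is a proper morphism to it from an
algebraic space that is smooth over $S$, which is an isomorphism over an open
subspace that is dense, and has dense inverse image, in every fibre over $S$.

All valuation rings will have algebraically closed fraction field. They are
therefore strictly Henselian, with algebraically closed residue field and
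divisible value group. We write the valuation multiplicatively, and a bar
denotes reduction.

\subsection{Curves and divisors}
A \emph{curve} $D\to B$ is a flat separated morphism of finite presentation
whose fibres are Cohen--Macaulay of pure dimension one. The fibres may be
non-reduced or empty. A \emph{divisor} is an effective Cartier divisor that is
finite and flat over $B$. A function with finitely many zeros on a fibre is a
non-zero-divisor on that fibre. So, if $B$ is Henselian local, the finite part
of the zero scheme of a function with finitely many zeros on the closed fibre is
a divisor.

The divisors form an open subspace $\Div(D/B)$ of the union of the Hilbert
spaces of points. It is smooth over $B$, since local equations can be lifted.

\subsection{Dilatations}\label{dil}
Let $\tau$ be a function on $B$, and $P$ a divisor with local equation $f$. The
\emph{dilatation} $D(P,\tau)$ is the closed subscheme
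$$f=\tau\varphi$$
of the total space of $\cO(P)$, where $\varphi$ is the fibre coordinate (cf.\
\cite[3.2]{BLR}). It is a curve over $B$. It equals $D$ where $\tau$ is
invertible, and over $\tau=0$ it is the total space of the normal bundle $N_P$.
If $\tau$ is a non-zero-divisor its ring is $\cO_D[f/\tau]$, which depends only
on $P$ modulo $\tau$.

Put $H=\Div(D/B)\times\bA^1$, where $\tau$ is now the coordinate on $\bA^1$. Let
$R$ be the affine blow-up of $H\times_{B\times\bA^1}H$ obtained by adjoining
$I/\tau$, where $I$ is the ideal of the diagonal. If $h$ is a system of \'etale
coordinates on $H$ over $B\times\bA^1$, then $R$ is given by $h'=h+\tau b$ with
new coordinates $b$. Thus both projections $R\to H$ are smooth. A pair of
divisors over a scheme on which $\tau$ is a non-zero-divisor lifts to $R$ if and
only if the two are congruent modulo $\tau$, and then uniquely. It follows that
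$R$ is a groupoid on $H$, and that the dilatation descends to the stack $[H/R]$.
Locally, congruent equations satisfy $f'=cf+\tau b$ with $c$ a unit, and the
dilatations are identified by $\varphi'=c\varphi+b$.

The stack $[H/R]$ is smooth over $B\times\bA^1$, with affine diagonal. It is the
Weil restriction of $\Div(D/B)$ along $\tau=0$ (cf.\ \cite{HKR}). Over
$\tau\neq0$ it is just $B\times\bG_m$. Over $\tau=0$ the groupoid is the tangent
bundle $H^0(P,N_P)$, acting on the dilatation by translations. There the stack
classifies a divisor $T$ together with a torsor under $N_T$, and the torsor is
the new curve.

\subsection{Towers}\label{towers}
Start with $D_0=C$ and apply (\ref{dil}) $r$ times. We get a stack that is
smooth over $\bA^r_S$ and carries curves
$$D_r\longrightarrow\cdots\longrightarrow D_1\longrightarrow D_0 .$$
The step from $D_{j-1}$ to $D_j$ is the $j$'th \emph{level}. It has a parameter
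$\tau_j$ and, over $\tau_j=0$, a \emph{centre} $T_j\subset D_{j-1}$.

A \emph{tower} of length $r$ and degree $n\geq1$ is a point of this stack,
together with a divisor $Z\subset D_r$ of degree $n$ and a $C$-morphism
$y\colon Z\to X$. We require that $Z\to T_j$ is surjective over $\tau_j=0$.

Over $\tau_j=0$ the curve $D_j$ is smooth over $T_j$. By the fibrewise criterion
all later divisors and curves are then flat over $T_j$. The image of $Z$ in
$T_j$ is therefore open and closed, so our requirement is an open condition.
Since $x$ is smooth, the towers form a stack $\cN_r$ that is smooth over
$\bA^r_S$. The torus $\bG_m^r$ acts on it by \emph{rescaling} the parameters.

\subsection{Trivial levels}\label{trivial}
Consider a tower over a valuation ring, possibly a field. It can be given by
divisors $P_j\subset D_{j-1}$, and we put $P_{r+1}=Z$. A level whose parameter
is a unit carries no information, and we drop such levels unless we say
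otherwise. The degrees of the $P_j$ then form a non-decreasing sequence. The
$j$'th level is \emph{trivial} if $\deg P_j=\deg P_{j+1}$, and the tower is
\emph{minimal} if no level is trivial.

If the $j$'th level is trivial, then $P_{j+1}$ embeds in $D_{j-1}$. It is
therefore locally given by $\varphi=b$, with $b$ a function on $D_{j-1}$.
Replacing $f$ by $f-\tau_jb$ we may take $b=0$, and then
$$D_{j+1}=D_{j-1}(P_j,\tau_j\tau_{j+1}).$$
So two levels merge into one. If $j=r$ the last level is simply removed.
Conversely, a factorisation of a parameter splits a level in two, and we may add
a last level along $Z$ with any parameter. None of this changes $Z$ and $y$.

When the parameters are non-zero these operations are inverse to each other. A
tower is then determined, up to rescaling, by its minimal tower and the values
$|\tau_1\cdots\tau_j|$.

\subsection{The stack of minimal towers}
Let $\cN\subset\cN_{n-1}$ be the open substack of towers of degree $n$ for which
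$T_j$ has degree $j$ over $\tau_j=0$, for $j=1,\dots,n-1$. Put
$$\cM=\cM_n(X/C)=[\cN/\bG_m^{n-1}].$$
Its points over a valuation ring are the minimal towers up to rescaling. The
norm of $(Z,y)$ gives a morphism $\rho\colon\cM\to\Sym^n(X/S)$. We let
$U\subset\Sym^n(X/S)$ be the open subspace of cycles whose $n$ points have
distinct images in $C$.

\begin{prop}\label{M}
The stack $\cM$ is smooth and of finite type over $S$. The morphism $\rho$ is an
isomorphism over $U$, and $\rho^{-1}(U)$ is dense in every fibre over $S$.
\end{prop}

\begin{proof}
To cover $\cN$ we need at the $j$'th level only the divisors of degree $j$ and
the empty divisor. Hence it is of finite type. If $\tau_j=0$ at a geometric
point, the image of $Z$ in $C$ has at most $j<n$ points. So $\rho^{-1}(U)$ lies
in the fibrewise dense open substack where all parameters are invertible. That
substack is the space of pairs $(Z\subset C,y)$. It is smooth over $\Div(C/S)$,
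and its fibrewise dense part where $Z$ is \'etale is $U$.
\end{proof}

\section{Tails and L\"uroth's theorem}

We now describe the towers over an algebraically closed field $k$, and decide
which of them to keep.

\subsection{Tails}\label{tails}
Let $Y$ be a smooth $k$-scheme, in practice a fibre of $x$. A \emph{tail} is a
tower for the projection $\bA^1\times Y\to\bA^1$ in which all parameters are
zero. Let $\cQ_r$ be the quotient of the stack of tails of length $r$ by the
translations of $\bA^1$. It is a smooth stack. We put $\cQ_{-1}=Y$.

Let $T$ be the first centre of a tail of length $r$, with $T=Z$ if $r=0$. It has
a monic equation $g(u)$, which trivialises $N_T$. Hence $D_1$ is a
$\bG_a$-torsor over $T$. By the flatness noted in (\ref{towers}), the rest of
the tail is a tower on the curve $D_1\to T$. So a tail of length $r$, over any
$k$-scheme, is the same as a pair
\begin{equation}\label{pair}
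(g,\mu),\qquad \mu\colon T\longrightarrow\cQ_{r-1}.
\end{equation}
If $r\geq1$, the values of $\mu$ at the points of $T$ are the \emph{branches} of
the tail. A tower on $C$ over $k$ has the same description once we trivialise
$N_T$, so it also has branches. The \emph{subtails} of a tower are its branches,
their branches, and so on.

A monic polynomial $P$ of positive degree is a finite flat map
$\bA^1\to\bA^1$, and we can pull towers back along it. For tails we have
$P^*(g,\mu)=(g\circ P,\mu\circ P)$.

\begin{defn}
A tail over $k$ is \emph{primitive} if it is not a pull-back under a polynomial
of degree at least two. A tower over $k$ is \emph{stable} if all its subtails
are primitive. A tail is \emph{rigid} if it is both stable and primitive.
\end{defn}

\begin{rem}\label{harmless}
These notions are unaffected by rescaling and by affine changes of coordinate.
A tail with $\deg g=1$ is primitive, and such tails form a copy of $\cQ_{r-1}$
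in $\cQ_r$. So the notions are also unaffected by trivial levels. A tower and
its pull-back have the same subtails.

For an example in characteristic $p$, take $g=u^p-u$ and $\mu$ constant. This
tail has the wild automorphism $u\mapsto u+1$, and it is a pull-back under $g$.
\end{rem}

\begin{prop}\label{luroth}
Let $\fa$ be a stable tail of length $r$.
\begin{enumerate}
\item We have $\fa=P^*\fb$ with $\fb$ rigid. The monic polynomial $P$ is unique
up to an additive constant, and $P$ determines $\fb$.
\item If $\fa$ is rigid, its automorphism group scheme in $\cQ_r$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\fa=(g,\mu)$. By induction on $r$, the points $w_1,\dots,w_l$ in the image
of $\mu$ have trivial automorphism group schemes. Each of them therefore has an
\'etale neighbourhood that is a smooth scheme, and maps from an Artinian local
scheme centred at $w_i$ lift uniquely to it. So $\mu$ has no automorphisms, and
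amounts to a homomorphism
$$\prod_i\widehat\cO_{\cQ_{r-1},w_i}\longrightarrow k[u]/(g).$$
Let $A$ be its image. Let $L\subseteq k(u)$ be the field generated by $g$ and by
the polynomials of degree less than $\deg g$ that represent elements of $A$.

The tail is a pull-back under $P$ if and only if $g\in k[P]$ and
$A\subseteq k[P]/(g)$. Since $k(P)\cap k[u]=k[P]$, this says that
$L\subseteq k(P)$. The tail $\fb$ with $\fa=P^*\fb$ is then unique, and its field
corresponds to $L$.

By L\"uroth's theorem $L$ is generated by one element. The pole of $g$ in $L$ has
only the place $u=\infty$ above it, so a generator with its pole there is a
polynomial. Thus $L=k(P)$ with $P$ monic, and $P$ is unique up to a constant.
This proves (1), and shows that $\fa$ is rigid exactly when $L=k(u)$.

As $\mu$ has no automorphisms, the group in (2) is the subgroup scheme
$G\subseteq\bG_a$ of translations that preserve $g$ and $\mu$. It is finite,
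because $g(h)=g(0)$ for $h$ in $G$. Hence it is the kernel of a monic additive
polynomial $P$, and $k[u]^G=k[P]$. It acts freely on $T$ with invariant ring
$k[P]/(g)$, and this ring contains $A$. So $L\subseteq k(P)$. If $\fa$ is rigid,
then $P$ has degree one and $G$ is trivial.
\end{proof}

We call the degree of $P$ in (1) the \emph{index} of $\fa$.

\begin{cor}\label{noaut}
A stable tower has trivial automorphism group scheme in $\cN_r$.
\end{cor}

\begin{proof}
An automorphism fixes the first centre, and is therefore an automorphism of
$\mu$.
\end{proof}

\subsection{Tangent spaces}\label{tangent}
Assume that $Y=\bA^e$, and let $\fb$ be a tail of length $r$ on the line with
coordinate $\varphi_0$. Each centre is Artinian, so we can trivialise the
torsors and choose global equations. This gives polynomials
$$f_j\in k[\varphi_0,\dots,\varphi_{j-1}]\quad(1\leq j\leq r+1),\qquad
f_{r+2}\in k[\varphi_0,\dots,\varphi_r]^e .$$
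Here $T_j$ is defined by $f_1,\dots,f_j$, the scheme $Z$ is defined by
$f_1,\dots,f_{r+1}$, and $y=f_{r+2}$.

Let $M$ be the $k[\varphi_0]$-module of all tuples $(h_1,\dots,h_{r+2})$ of the
same shape. Every first order deformation of $\fb$ in the stack of tails is
given by equations $f_j+\epsilon h_j$. We denote the space of such deformations by
$\cT(\fb)$. The infinitesimal translation is the class $\xi$ of the tuple
$(\partial f_j/\partial\varphi_0)_j$.

\begin{lem}\label{tensor}
The space $\cT(\fb)$ is a quotient $k[\varphi_0]$-module of $M$. For a monic
polynomial $\varphi_0=P(u)$ we have, compatibly with the equations,
$$\cT(P^*\fb)=\cT(\fb)\otimes_{k[\varphi_0]}k[u].$$
\end{lem}

\begin{proof}
Two systems of equations for one deformation differ by the choice of
representing polynomials, of a generator for the ideal of each divisor, and of
an origin in each torsor. A change of generator rescales the next coordinate,
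by (\ref{dil}). Hence $\cT(\fb)=M/M_0$, where $M_0$ is spanned by the following
tuples, with $c$ running through $k[\varphi_0,\dots,\varphi_{j-1}]$.
\begin{enumerate}
\item A multiple of $f_i$ in a place $l>i$, for $1\leq i\leq r+1$.
\item The polynomial $cf_j$ in place $j$, together with
$-c\varphi_j\,\partial f_l/\partial\varphi_j$ in every place $l>j$, for
$1\leq j\leq r+1$. The latter terms are absent if $j=r+1$.
\item The polynomial $c\,\partial f_l/\partial\varphi_j$ in every place $l>j$,
for $1\leq j\leq r$.
\end{enumerate}
No derivative with respect to $\varphi_0$ occurs. So $M_0$ is a submodule, and the
substitution $\varphi_0=P(u)$ tensors both $M$ and $M_0$ with $k[u]$.
\end{proof}

\section{Changing the scale}

In this section $V$ is a valuation ring with residue field $k$, and
$X=\bA^1\times\bA^e$. We write down a chart in which the scale of the coordinate
on $\bA^1$ can be changed.

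\subsection{The chart}\label{chart}
Fix an integer $q\geq1$ and a rigid tail $\fb$ of length $r$, with equations $f_j$
as in (\ref{tangent}). By Proposition (\ref{luroth}) the class $\xi$ is not zero.
Choose tuples $h_i=(h_{ij})_j$, for $1\leq i\leq N$, that together with $\xi$ form
a basis of $\cT(\fb)$. Their classes form a basis of the tangent space
$\cT(\fb)/k\xi$ of $\cQ_r$ at $\fb$. Lift the coefficients of all these
polynomials to $V$.

Let $\mathbf{E}$ be the affine space over $V$ with coordinates
$\tau_0,\dots,\tau_r$, $a_m$ and $z_{i,m}$, where $0\leq m<q$ and $1\leq i\leq N$.
Put
$$P(u)=u^q+\sum_ma_mu^m,\qquad z_i(u)=\sum_mz_{i,m}u^m,\qquad
F_j=f_j+\sum_iz_i(u)h_{ij},$$
and consider the system
\begin{equation}\label{system}
P(u)=\tau_0\varphi_0,\qquad F_j=\tau_j\varphi_j\ \ (1\leq j\leq r),\qquad
F_{r+1}=0,\qquad y=F_{r+2}.
\end{equation}
We shall use $k$-points of $\mathbf{E}$ with $\tau_1=\dots=\tau_r=0$ and all
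$z_{i,0}=0$. Such a point is
\begin{itemize}
\item of the \emph{first kind} if all $z_{i,m}=0$ and $\tau_0$ is $0$ or $1$;
\item of the \emph{second kind} if $P=u^q$ and $\tau_0=0$.
\end{itemize}
In both cases the $z_i(u)$ are nilpotent on the curve $P(u)=\tau_0\varphi_0$. So
the system defines a stable tower of length $r+1$ on the $u$-line. We number its
levels from $0$, and keep level $0$ even when $\tau_0=1$. Over the Henselisation
of $\mathbf{E}$ at such a point the system still defines a tower, if we take as
divisors the finite parts of the zero schemes of $P$ and of the $F_j$.

\begin{prop}\label{etale}
Let $w$ be a point of either kind. The system \eqref{system} gives a bijection
between the $V$-points of $\mathbf{E}$ that reduce to $w$ and the isomorphism
classes of towers over $V$ whose closed fibre is the tower of $w$.
\end{prop}

\begin{proof}
The system defines a morphism from an \'etale neighbourhood of $w$ to
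$\cN_{r+1}$. The image of $w$ has no automorphisms and $V$ is Henselian, so it is
enough to show that this morphism is \'etale at $w$. Both sides are smooth over
the space $\bA^{r+1}_V$ of parameters. We may therefore fix the parameters at
their values at $w$.

Suppose that $\tau_0=0$. By \eqref{pair} the target consists of the pairs of a
monic polynomial of degree $q$ and a map from its zero scheme to $\cQ_r$. The
equations $f_j+\sum_iz_ih_{ij}$ define an isomorphism $\chi$ between the formal
neighbourhoods of $0$ in $\bA^N$ and of $\fb$ in $\cQ_r$. Our morphism sends
$(P,z)$ to $(P,\chi\circ z)$. Every function on the zero scheme of $P$ is given by
exactly one polynomial of degree less than $q$. So the morphism is an
isomorphism on formal neighbourhoods.

Suppose that $\tau_0=1$. Then $\varphi_0=P(u)$, the target is the stack of tails of
length $r$, and the image of $w$ is $P^*\fb$. The derivatives with respect to
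$a_m$ and $z_{i,m}$ are $u^m\xi$ and $u^mh_i$. The ring $k[u]$ has the basis
$1,u,\dots,u^{q-1}$ over $k[\varphi_0]$. By Lemma (\ref{tensor}) these derivatives
therefore form a basis of $\cT(P^*\fb)$.
\end{proof}

\subsection{Magnification}\label{magnify}
Let $\alpha$ be a tower over $V$ on the $u$-line, with non-zero parameters and
stable closed fibre. Assume that its first level is $P(u)=\tau_0\varphi_0$, where
$P=u^q+\sum a_mu^m$ and where $\tau_0$ and the $a_m$ are non-units. The closed
fibre then has a single branch $\fb$, which is rigid. Let $s$ be a non-unit with
\begin{equation}\label{range}
|\tau_0|\leq|s|^q,\qquad |a_m|\leq|s|^{q-m}\quad(0\leq m<q).
\end{equation}
Put $u=su'$, $P(u)=s^qP'(u')$ and $\tau_0=s^q\tau_0'$. The curve
$P'(u')=\tau_0'\varphi_0$ is finite over the curve $P(u)=\tau_0\varphi_0$, and the
two have the same generic fibre. Pull all later divisors, and $y$, back to it.
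We obtain a tower $\alpha^s$ on the $u'$-line with the same generic fibre as
$\alpha$. Neither \eqref{range} nor $\alpha^s$ changes if $P$ is changed modulo
$\tau_0$. If $\tau_0'$ is a unit, we rescale $\tau_0$ so that $\tau_0'=1$.

On the closed fibre of $\alpha^s$ we have $u=0$. So this fibre is the pull-back
under $\bar P'$ of $\fb$ if $\tau_0'=1$. Otherwise it is the pull-back of the tail
that has $\deg g=1$ and branch $\fb$. In both cases \emph{the closed fibre of
$\alpha^s$ is stable of index $q$}.

The same holds for a tower without levels. We then let $P$ be the equation of $Z$,
put $\tau_0=0$, and pull $y$ back to the zero scheme of $P'$.

In the chart (\ref{chart}) magnification is the substitution
\begin{equation}\label{subst}
a_m'=a_m/s^{q-m},\qquad\tau_0'=\tau_0/s^q,\qquad z_{i,m}'=s^mz_{i,m},
\end{equation}
with $\tau_1,\dots,\tau_r$ unchanged. It takes a $V$-point with reduction of the
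second kind to a $V$-point with reduction of the first kind.

\section{Stable models}

We now prove that the stable towers form an open substack of $\cM$ that is
proper over the symmetric product. The main point is the valuative criterion
for families of distinct points.

\begin{thm}\label{model}
Let $V$ be a valuation ring over $S$, and let $p_1,\dots,p_n$ be $V$-points of $X$
whose generic points have distinct images in $C$. Up to rescaling, there is
exactly one minimal tower over $V$ that has these points as generic fibre and
whose closed fibre is stable.
\end{thm}

\begin{proof}
We call such a tower a stable model. Its parameters are non-zero by Proposition
(\ref{M}). We use induction on $n$, the case $n=1$ being clear.

\smallskip\noindent\emph{Several clusters.}
Suppose that the reductions of the $x(p_i)$ are not all equal, and group the
points into clusters according to these reductions. As $V$ is Henselian, all the
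divisors of a tower decompose in the same way. So a tower is a collection of
towers with the same parameters, one for each cluster. It is stable if and only
if these are. By induction each cluster has a unique stable model. By
(\ref{trivial}) we can insert trivial levels so that all of them have the same
parameters, and this proves existence.

Given two stable models, we insert trivial levels so that they have the same
parameters. Their parts for each cluster then have the same minimal tower and
the same parameters, so they agree by (\ref{trivial}). This proves uniqueness.

\smallskip\noindent\emph{Reduction to affine space.}
Suppose from now on that there is one cluster. Dilatations commute with \'etale
base change, and finite $V$-schemes lift uniquely along \'etale maps once the
lifts of their closed points are given. Choose an \'etale coordinate on $C$ that
vanishes at $x(p_1)$. Choose also \'etale coordinates on $X$ over $C$ near the
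reductions of the $p_i$, taking distinct values at distinct reductions. We may
then assume that $X=\bA^1\times\bA^e$ and $x(p_1)=0$.

\smallskip\noindent\emph{Existence.}
Choose $t$ with $|t|=\max_i|x(p_i)|$, and put $x=tu'$. On the $u'$-line there are
several clusters, so there is a stable model. It therefore suffices to prove the
following. \emph{If $\gamma$ is a tower on the $u'$-line with non-zero parameters and
stable closed fibre, and $0<|t|<1$, then there is such a tower on the line $x=tu'$
with the same generic fibre.} At the end we pass to the minimal tower.

We use induction on the index $q$ of the closed fibre $\bar P^*\fb$ of $\gamma$. Add
a level with parameter $1$ to $\gamma$, and take the chart for $q$ and $\fb$. By
Proposition (\ref{etale}), $\gamma$ comes from a $V$-point
$(a',\tau_0'=1,\tau_1,\dots,\tau_r,z')$ with reduction of the first kind. Choose
$s$ with
$$|s|=\max\bigl(|t|,\ |z'_{i,m}|^{1/m}\ \text{for } m\geq1\bigr),$$
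taking $s=t$ if possible. Then $0<|s|<1$. Solving \eqref{subst} for $a$, $\tau_0$
and $z$ gives a $V$-point with reduction of the second kind. Its tower $\alpha$
lives on the line $u=su'$ and satisfies $\alpha^s=\gamma$. So it has the right
generic fibre. Its closed fibre is $(u^q,\chi\circ\bar z)$, which is stable.

If $s=t$ we are done, and this is always so when $q=1$. Otherwise some $z_{i,m}$
with $m\geq1$ is a unit. Then $\chi\circ\bar z$ is not constant, so the closed fibre
of $\alpha$ has index less than $q$. We apply the induction hypothesis to $\alpha$
and $t/s$.

\smallskip\noindent\emph{Uniqueness.}
Write $u$ for the coordinate on the line. Let $\alpha$ and $\beta$ be stable
models, whose first centres have degrees $q_\alpha$ and $q_\beta$. For a tower
without levels we take this degree to be $n$. We use descending induction on
$q_\alpha+q_\beta$. Both towers are as in (\ref{magnify}). Choose $s$ with $|s|$ as
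small as possible such that \eqref{range} holds for both. Then $0<|s|<1$, and
$\alpha^s$ and $\beta^s$ are stable models on the $u'$-line.

We claim that $\alpha^s=\beta^s$. This is known if there are several clusters on
the $u'$-line, so suppose that there is one. We may assume that equality holds in
one of the conditions \eqref{range} for $\alpha$. If $\tau_0'$ were a non-unit, then
$\bar P'$ would differ from $u'^{q_\alpha}$. It would also vanish at $0$, because $Z$
has a point over $u'=0$. So it would have two distinct roots, each of them under a
point of $Z$, contrary to our assumption. Hence $\tau_0'$ is a unit, and the first
level of $\alpha^s$ is dropped. As $\alpha$ is minimal, the first centre of $\alpha^s$
has degree greater than $q_\alpha$. That of $\beta^s$ has degree at least $q_\beta$, and
the claim follows by induction.

It remains to recover $\alpha$ from $\alpha^s$. Both $q_\alpha$ and $q_\beta$ equal the
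index $q$ of the common closed fibre. If $q=n$, neither tower has any levels, and
both equal $(Z,y)$ with $Z$ the closure of the generic fibre in the $u$-line. So
let $q<n$.

The parameter $\tau_0'$ is a unit exactly when the first centre of $\alpha^s$ has
degree greater than $q$. So it is a unit for both towers or for neither. After
rescaling we may therefore assume that $\alpha$ and $\beta$ have the same parameters,
with $\tau_0'$ equal to $1$ or a non-unit. By Proposition (\ref{luroth}) and the
description of the closed fibre in (\ref{magnify}), they have the same branch $\fb$
in $\cQ_r$. By Proposition (\ref{etale}) they come from $V$-points $w_\alpha$ and
$w_\beta$ of the chart for $q$ and $\fb$, with reductions of the second kind.

The images of $w_\alpha$ and $w_\beta$ under \eqref{subst} have reductions of the first
kind, given by polynomials $\bar P'_\alpha$ and $\bar P'_\beta$. These polynomials are
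equal. Indeed, if $\tau_0'$ is a non-unit, both are the monic equation of the first
centre of $\alpha^s$. If $\tau_0'=1$, they differ by a constant by Proposition
(\ref{luroth}), and translation by this constant preserves the rigid tail $\fb$.
So the two images have the same reduction and define the same tower. By
Proposition (\ref{etale}) they coincide. Hence $w_\alpha=w_\beta$ and $\alpha=\beta$.
\end{proof}

The next lemma removes the restriction on the generic point.

\begin{lem}\label{glue}
Let $\cY$ be an algebraic stack with separated diagonal that is smooth and of
finite type over $S$. Let $\cY\to W$ be a morphism to a separated algebraic space
of finite type over $S$. Assume that it is an isomorphism over an open subspace
$W^\circ$ whose inverse image is fibrewise dense. Let $\cY'$ be a set of points of
$\cY$. Assume that, for every valuation ring, every point of $W$ over that ring
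with generic point in $W^\circ$ has a unique lift to $\cY$ with closed point in
$\cY'$.
\begin{enumerate}
\item Given two points of $\cY$ over a valuation ring $R$, with closed points in
$\cY'$, every isomorphism of their generic fibres over $S$ extends over $R$.
\item If $\cY'$ is open, then it is proper over $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the fraction field of $R$, and $\eta$ a $K$-point of $\cY$. Let $V_1$ be the
integral closure of $K[[t]]$ in an algebraic closure of $K((t))$. By smoothness
and density, $\eta$ is the reduction of a $V_1$-point $\tilde\eta$ whose generic
point lies over $W^\circ$. The ring $V=R\times_KV_1$ is a valuation ring with the
same fraction field as $V_1$.

An $R$-point and a $V_1$-point of an algebraic stack that agree over $K$ glue to a
$V$-point. To see this, lift the first to a smooth affine chart. As $V_1$ is
Henselian, the second has a lift that agrees with it over $K$, and points of an
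affine scheme glue.

For (1), glue both points to $\tilde\eta$, using the given isomorphism. The two
$V$-points have the same generic point, and hence the same image in $W$. So they
are isomorphic. Over $V_1$ the isomorphism is an automorphism of $\tilde\eta$ that is
generically trivial, and therefore trivial. Its restriction to $R$ thus extends
the given isomorphism.

For (2), separatedness follows from (1). Let $\eta$ be a $K$-point of $\cY'$ whose
image extends to an $R$-point of $W$. Glue this $R$-point to the image of
$\tilde\eta$, and lift the resulting $V$-point of $W$ to $\cY'$. The restriction of
the lift to $V_1$ is $\tilde\eta$, by uniqueness. Its restriction to $R$ therefore
extends $\eta$.
\end{proof}

\begin{thm}\label{proper}
The stable towers form an open substack $\cM^{\st}_n(X/C)$ of $\cM_n(X/C)$. It is
smooth over $S$, proper over $\Sym^n(X/S)$, and an isomorphism over $U$. It is the
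quotient of a smooth algebraic space by $\bG_m^{n-1}$.
\end{thm}

\begin{proof}
By Theorem (\ref{model}), the set of stable towers satisfies the hypothesis of
Lemma (\ref{glue}). Once we know that this set is open, properness follows from
the lemma and the last assertion from Corollary (\ref{noaut}). We prove openness
by induction on $n$, for all $X\to C\to S$ at once.

Stratify $\cM$ by the vanishing of the parameters. On each stratum the centres
parametrise the subtails. The non-primitive tails of bounded degree are the
image of the morphism $(P,\fb)\mapsto P^*\fb$, with $\deg P\geq2$, which is of
finite type. So stability is a constructible condition. It remains to show that
a tower over a valuation ring $R$ with stable closed fibre has stable generic
fibre.

Suppose that it does not. Choose a non-primitive subtail of the generic fibre
all of whose own subtails are primitive. It lies over a point of some centre
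$T_j$, where $\tau_j=0$ in $R$. As $T_j$ is finite over $R$, this point extends to a
section. Over the section we find a tower $\beta$ on $\bA^1_R$, of some degree
$n'\leq n$. It is a tower for $\bA^1\times X\to\bA^1\times C$ over the base $C$. Its
closed fibre is a subtail of a stable tower, and is therefore rigid. By Remark
(\ref{harmless}) we may replace $\beta$ by its minimal tower.

The generic fibre of $\beta$ is $P^*\fb$, with $\fb$ stable and $q=\deg P\geq2$.
Normalise $P$ to vanish at a point of the first centre. All its roots are then
images of points of $Z$, so $P\in R[u]$. It follows that the cycle of $\fb$ extends
over $R$. Since $n'/q<n$, the induction hypothesis shows that $\fb$ extends to a
minimal tower over $R$ with stable closed fibre.

The pull-back of this tower under $P$ is minimal, has stable closed fibre, and has
the same generic fibre as $\beta$. By Lemma (\ref{glue})(1) it is isomorphic to
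$\beta$, up to rescaling. So the closed fibre of $\beta$ is a pull-back under
$\bar P$, which contradicts its rigidity.
\end{proof}

\section{Families that are smooth over a curve}

The stabilisers that remain are subgroups of a torus. They can be removed in
every characteristic.

\subsection{Destackification}
We use the following theorem of Bergh (\cite[Theorem 1.2]{Be}). Let $\cY$ be an
algebraic stack that is smooth and of finite presentation over a quasi-compact
scheme $S$, with finite inertia and diagonalisable stabilisers. Then there is a
finite sequence of blow-ups in $S$-smooth centres of positive codimension, and of
root constructions along $S$-smooth divisors, after which the coarse space is
smooth over $S$.

\begin{lem}\label{destack}
Let $\cY$ be the quotient of a smooth algebraic space over $S$ by a split torus.
Let $\cY\to\Sym^n(X/S)$ be proper, and an isomorphism over an open subspace that
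is fibrewise dense and has fibrewise dense inverse image. Then $\Sym^n(X/S)$ has a
resolution.
\end{lem}

\begin{proof}
The stabilisers are subgroup schemes of the torus, so they are diagonalisable.
The inertia is affine, and it is proper because $\cY$ is separated. So it is
finite, and Bergh's theorem applies. Each step of the sequence is proper, and is
an isomorphism between fibrewise dense open substacks. The coarse space of the
last stack is therefore a resolution.
\end{proof}

\begin{thm}\label{overcurve}
If $X$ is smooth over a smooth curve over $S$, as in Section 1, then $\Sym^n(X/S)$
has a resolution for every $n$.
\end{thm}

\begin{proof}
Apply the lemma to the stack of Theorem (\ref{proper}).
\end{proof}

\begin{cor}\label{examples}
For all $n$ and $d$ the spaces $\Sym^n(\bA^d_{\bZ})$ and $\Sym^n(\bP^d_{\bZ})$ have
resolutions that are smooth over $\bZ$. If $X$ is any smooth separated $S$-scheme of
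finite type and pure relative dimension, then $\Sym^n(X\times\bP^1/S)$ has a
resolution.
\end{cor}

\begin{proof}
Symmetric products of smooth curves are smooth, so we may assume that the total
relative dimension is at least two. Only projective space needs comment. Its
blow-up along a linear subspace of codimension two is smooth over $\bP^1$, and the
blow-up induces a proper and fibrewise birational map of symmetric products.
\end{proof}

\section{Critical points}

Most varieties have no birational model that is both proper and smooth over a
curve. In this section we allow $x$ to have critical points. We expand $X$ and $C$
so that the map becomes smooth near every cycle, and then use Theorem
(\ref{proper}) over the base of the expansion.

\subsection{Ordinary critical points}\label{ordinary}
Let $X$ and $C$ be smooth, separated and of finite type over $S$, of relative
dimensions $d\geq2$ and $1$. We say that $x\colon X\to C$ has \emph{ordinary critical
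points} if the zero scheme $\Sigma$ of $dx$ is finite and \'etale over $S$, and maps
into a closed subscheme $F\subset C$ that is finite and \'etale over $S$.

A local equation of $F$ then pulls back to the square of the ideal of $\Sigma$, and
its quadratic part has a non-degenerate bilinear form. Let $\tilde X$ be the blow-up
of $X$ along $\Sigma$, with exceptional divisor $E$. On $\tilde X$ we have
$$x^*F=G+2E,$$
where $G$ and $E$ are smooth over $S$ and meet transversally.

\subsection{Magnifying along divisors}
Let $s$ and $t$ be functions on an $S$-scheme $B$. Let $\tilde X(s,t)$ be the scheme
over $\tilde X\times_SB$ of trivialisations of $\cO(G)$ and $\cO(E)$ that take the
canonical sections to $s$ and $t$. If $\gamma$ and $\epsilon$ are local equations of
$G$ and $E$, it is given by
$$\gamma=s\gamma',\qquad\epsilon=t\epsilon',$$
where $\gamma'$ and $\epsilon'$ are new invertible variables. It is smooth over $B$,
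because $G$ and $E$ are smooth and transversal. In the same way the divisor $F$ and
a function $w$ on $B$ define a smooth curve $C(w)$ over $B$.

\begin{lem}\label{smoothchart}
The map $x$ induces a smooth morphism $\tilde X(s,t)\to C(st^2)$.
\end{lem}

\begin{proof}
With suitable local equations the morphism is given by the function
$\gamma'\epsilon'^2$. It is enough to check smoothness over a geometric point of $B$.

If $s$ and $t$ are non-zero, the morphism is the restriction of $x$ over
$C\setminus F$. If $s=0$, then $\gamma'$ is a free invertible coordinate, and the
derivative with respect to it does not vanish. If $s\neq0$ and $t=0$, the source is
the union of the tangent spaces of $X$ at the critical points, each with its quadric
cone removed. The function is then a multiple of the quadratic form. As the
bilinear form is non-degenerate, the differential vanishes only at the origin.
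\end{proof}

\subsection{The expansions}
Let $B_0=\bA^{2n}_S$ have coordinates $\sigma_1,\dots,\sigma_n,\theta_1,\dots,\theta_n$,
and let $\mathbf{T}=\bG_m^{2n}$ be its torus. Put
$$s_i=\sigma_1\cdots\sigma_i,\qquad t_j=\theta_1\cdots\theta_j.$$
Subdividing the fan, we find a proper birational toric morphism $B\to B_0$, with
$B$ smooth over $S$, such that locally on $B$ the monomials $s_it_j^2$ are totally
ordered by divisibility.

Glue the schemes $\tilde X(s_i,t_j)$, for $1\leq i,j\leq n$, to a scheme $\cX$ over
$B$. Here two of them are identified over the open subset of $B$ where both
$s_i/s_{i'}$ and $t_j/t_{j'}$ are units. In the same way glue the curves
$C(s_it_j^2)$ to a curve $\cC$ over $B$, identifying two of them where the ratio of
their monomials is a unit.

Both $\cX$ and $\cC$ are separated over $B$. Indeed, consider two curves $C(w)$ and
$C(w')$. Locally we have, say, $w'=\lambda w$. Let $\omega$ and $\omega'$ be their new
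variables. Their overlap is the closed subscheme $\omega=\lambda\omega'$ of their
fibre product over $C\times_SB$, since this equation forces $\lambda$ to be a unit.
The same argument applies to $\cX$, one variable at a time. By Lemma
(\ref{smoothchart}) we obtain smooth $\mathbf{T}$-equivariant morphisms
$$\cX\longrightarrow\cC\longrightarrow B.$$

Consider the $n$-tuples $(p_1,\dots,p_n)$ in $\cX$ for which there are permutations
$\pi$ and $\pi'$ with
\begin{equation}\label{admissible}
p_a\in\tilde X(s_{\pi(a)},t_{\pi'(a)})\qquad(a=1,\dots,n).
\end{equation}
They form an open set that is invariant under $\Sgot_n$ and $\mathbf{T}$. Let $\Omega$
be its image in $\Sym^n(\cX/B)$. Let $\cY$ be the quotient by $\mathbf{T}$ of the part
of $\cM^{\st}_n(\cX/\cC)$ that lies over $\Omega$.

\begin{thm}\label{critical}
If $x\colon X\to C$ has ordinary critical points, then $\cY$ is smooth over $S$ and
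proper over $\Sym^n(X/S)$, and $\Sym^n(X/S)$ has a resolution.
\end{thm}

\begin{proof}
By Theorem (\ref{proper}), applied over $B$, the stack $\cY$ is the quotient of a
smooth algebraic space over $S$ by $\bG_m^{n-1}\times\mathbf{T}$. It maps to
$W=\Sym^n(\tilde X/S)$, which is proper and fibrewise birational over $\Sym^n(X/S)$.

Let $W^\circ$ consist of the cycles that avoid $G\cup E$ and have $n$ distinct images
in $C$. Over $W^\circ$ condition \eqref{admissible} forces all $s_i$ and $t_j$ to be
units. So the point of $B$ lies in the torus, and $\cY\to W$ is an isomorphism over
$W^\circ$. The inverse image of $W^\circ$ is fibrewise dense, by Proposition (\ref{M})
and smoothness over $B$.

Let $V$ be a valuation ring. A $V$-point of $W$ with generic point in $W^\circ$ is the
sum of $n$ points $p_a\in\tilde X(V)$. A lift to $\Omega$ satisfies
\eqref{admissible} over $V$, so that
$$|s_{\pi(a)}|=|\gamma(p_a)|,\qquad|t_{\pi'(a)}|=|\epsilon(p_a)|.$$
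Thus $|s_1|\geq\dots\geq|s_n|$ is the list of the $|\gamma(p_a)|$ in decreasing order,
and similarly for the $t_j$. This determines a $V$-point of $B_0$ up to
$\mathbf{T}(V)$, and that point lifts uniquely to $B$. Conversely, with this choice the
$p_a$ lift uniquely to $\cX$ and satisfy \eqref{admissible}. By Theorem (\ref{model})
the resulting point of $\Omega$ lifts uniquely to $\cM^{\st}_n(\cX/\cC)$.

Lemma (\ref{glue}) now shows that $\cY$ is proper over $W$, and Lemma (\ref{destack})
gives the resolution.
\end{proof}

\section{Symmetric products of smooth varieties}

It remains to find a function with ordinary critical points. This is the
existence of Lefschetz pencils (cf.\ \cite{Ka}). We include the argument, as our
varieties need not be projective.

\begin{lem}\label{pencil}
Let $X\subseteq\bP^m_k$ be a smooth locally closed subscheme of pure dimension
$d\geq2$ over a field $k$. Assume that $k$ has characteristic different from $2$, or
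that $d$ is even. Then a general pencil of cubics has a base locus on $X$ that is
smooth of codimension two. The map from the blow-up of the base locus to $\bP^1$
has a finite \'etale critical scheme, which embeds in $\bP^1$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed. Cubics generate the $2$-jets at
each point of $X$, and the $1$-jets at each pair of distinct points.

At a given point it is $d+1$ conditions on the pencil that the point is a base
point at which the two differentials are dependent. So this happens nowhere for a
general pencil, and the map to $\bP^1$ is smooth along the exceptional divisor.

Away from the base locus, being critical at a given point is $d$ conditions. By our
assumption there is a quadratic form in $d$ variables whose bilinear form is
non-degenerate. So degeneracy of the Hessian is one further condition. Hence the
critical scheme of a general pencil is \'etale, and therefore finite. Finally, it
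is $2d+1$ conditions that two given points are critical with the same value.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth quasi-projective scheme of pure dimension $d$ over an infinite
field $k$. Assume that $k$ has characteristic different from $2$, or that $d$ is
even. Then $\Sym^nX$ has a resolution for every $n$.
\end{thm}

\begin{proof}
For $d\leq1$ the symmetric product is smooth. Let $d\geq2$. As $k$ is infinite, there
is a pencil as in the lemma that is defined over $k$. The blow-up $X'$ of its base
locus is smooth, and has a map to $\bP^1$ with ordinary critical points. By Theorem
(\ref{critical}) the space $\Sym^nX'$ has a resolution, and $\Sym^nX'\to\Sym^nX$ is
proper and birational.
\end{proof}

\begin{thm}\label{goodred}
Let $S$ be the spectrum of a Noetherian local ring with infinite residue field $k$,
and let $X\to S$ be smooth and projective of relative dimension $d$. Assume that $k$
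has characteristic different from $2$, or that $d$ is even. Then $\Sym^n(X/S)$ has
a resolution, which is smooth and proper over $S$.
\end{thm}

\begin{proof}
We may assume that $d\geq2$. Embed $X$ in $\bP^m_S$, choose a pencil on the closed
fibre as in the lemma, and lift the two cubics. As $X$ is proper, the base locus is
smooth over $S$. Let $X'$ be its blow-up.

The critical scheme $\Sigma$ of $X'\to\bP^1_S$ is proper over $S$ and is locally
defined by $d$ equations. Its closed fibre is \'etale, so $\Sigma$ is finite and
\'etale over $S$. The map $\Sigma\to\bP^1_S$ is a closed immersion, because it is one
on the closed fibre. Thus $X'\to\bP^1_S$ has ordinary critical points, and we
conclude by Theorem (\ref{critical}).
\end{proof}

\begin{cor}
Let $X$ be a quasi-projective variety of dimension three, possibly singular, over an
infinite perfect field of characteristic different from $2$. Then every $\Sym^nX$
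admits a proper birational morphism from a smooth algebraic space.
\end{cor}

\begin{proof}
By Cossart and Piltant (\cite{CP}) there is a projective birational morphism
$X'\to X$ with $X'$ smooth. Apply Theorem (\ref{main}) to $X'$.
\end{proof}

\begin{rem}
The restriction in characteristic $2$ is used only in Lemma (\ref{pencil}). In an
odd number of variables every Hessian is then degenerate, and the last case of the
proof of Lemma (\ref{smoothchart}) breaks down. We do not know how to treat such
critical points. Theorem (\ref{overcurve}) and Corollary (\ref{examples}) are not
affected.
\end{rem}

\end{document}
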